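\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,float}
\usepackage[hidelinks]{hyperref}
\floatstyle{boxed}
\newfloat{Problem}{H}{prb}
\newfloat{Protocol}{H}{prt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\title{Polynomial Lower Bounds for Multiphase Disjointness\\ with Fast Insertions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We strengthen the cell-probe trade-off for insert-only multiphase Disjointness. With logarithmic word size, unrestricted preprocessing and insertion time $t_u=\rho\log n$, the query time is
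\[
\Omega\!\left(\frac{2^{c/\rho}\,\log^2 n}{\log(2+\rho)\,\log(2+\rho\log\log n)}\right)
\]
for a constant $c>0$, even with amortization and two-sided error. This implies Ko's trade-off, which never exceeds $(\log n/\log\log n)^2$. The new bound is $\Omega(\log^2n/\log\log\log n)$ for logarithmic insertion time, superpolylogarithmic for $t_u=o(\log n/\log\log n)$, and polynomial for constant $t_u$.

When the preprocessed sets occupy near-linear space, we obtain a tight polynomial bound throughout the range $t_u=o(\log n/\log\log n)$. After $k\le n^{1/2-\eps}$ insertions a query needs $\Omega(k)$ probes, so testing the inserted elements one at a time is optimal.

The first proof samples runs of insertions in place of memory cells. The second hides the probes of the insertions in a sample of the preprocessed memory. Both end with the same corruption bound.
\end{abstract}

\section{Introduction}

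\Pat's multiphase problem \cite{Pat10} is a common source of hardness for dynamic data structures. One preprocesses $n$ subsets of $[n]$, inserts elements into a set $X$, and then asks whether a named set avoids $X$. Ko \cite{Ko26b} recently proved that insertion time $t_u$, query time $t_q$ and word size $w=\Theta(\log n)$ must satisfy
\begin{equation}\label{eq:ko}
t_q=\Omega\!\left(\left(\frac{\log n}{\log(t_uw)}\right)^2\right),
\end{equation}
and derived the same bound for many graph, geometric and string problems.

Because of the factor $w$, this trade-off is flat for all $t_u$ up to polylogarithmic. It allows constant-time insertions together with $O(\log^2n)$-time queries. We rule this out: constant insertion time forces polynomial query time, and more generally
\[
t_q\ \ge\ n^{\Omega(1/t_u)} .
\]
This is one end of a single trade-off that contains \eqref{eq:ko} and is asymptotically stronger whenever $t_u\le\log^{1+o(1)}n$. With near-linear space, the query time stays polynomial for all $t_u=o(\log n/\log\log n)$. Neither result restricts the adaptivity of the data structure.

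\subsection{Previous work}

\subsubsection{The multiphase problem}

Polynomial lower bounds are known for non-adaptive data structures \cite{BL15} and semi-adaptive ones \cite{KW20,DL20}. Clifford, Gr{\o}nlund and Larsen \cite{CGL15} showed that very fast queries force polynomial update time. Our results concern the opposite end of the trade-off.

Ko reached the quadratic-logarithmic scale for general data structures with a 2.5-round communication game, first for Inner Product \cite{Ko26a} and then for Disjointness \cite{Ko26b}. He later extended \eqref{eq:ko} to amortized insertions and bounded error \cite{Ko26c}, and to sets so sparse that scanning them matches the bound \cite{Ko26d}. With logarithmic words, none of these query bounds exceeds $(\log n/\log\log n)^2$.

\subsubsection{Cell-probe trade-offs}

Quadratic-logarithmic bounds began with Larsen \cite{Lar12}, who combined the Chronogram method \cite{FS89} with cell sampling \cite{PTW10}. Boolean problems were treated in \cite{LWY20,LY25}, and range parity most recently in \cite{RP26}.

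The cost of very fast updates has been studied for other problems. \Pat{} and Demaine \cite{PD06} proved trade-offs of the form $t_u\log(t_q/t_u)=\Omega(\log n)$ for partial sums and fully dynamic connectivity. \Pat{} and Thorup \cite{PT11} showed that worst-case update time $o(\log n/\log\log n)$ forces almost linear query time for incremental connectivity. In our problem the only output is one bit, which rarely depends on any given short interval of insertions. Moreover, a data structure that stores $X$ as an array of flags can answer ``disjoint'' without reading any cell that an insertion wrote. A proof must therefore also account for the probes into the preprocessed memory.

\subsection{Our results}

\paragraph{Main result: a stronger trade-off.}
The problem is that of \cite{Ko26b}.

\begin{Problem}
\begin{itemize}[leftmargin=*]
\item \emph{Phase I.} Preprocess $S_1,\dots,S_n\subseteq[n]$ at no cost.
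\item \emph{Phase II.} Starting from $X=\emptyset$, process insertions into $X$, in time $t_u$ per insertion.
\item \emph{Phase III.} Given $q\in[n]$, decide in time $t_q$ whether $S_q\cap X=\emptyset$.
\end{itemize}
\caption{Insert-only multiphase Disjointness\label{prob}}
\end{Problem}

\begin{theorem}[Main theorem, informal]\label{thm:informal}
Let $w\ge\log n$ and $\rho:=t_uw/\log^2n$. There is an absolute constant $c>0$ such that every data structure for Problem~\ref{prob} with error $1/3$, amortized insertion time $t_u$ and expected query time $t_q$ satisfies
\begin{equation}\label{eq:main}
t_q=\Omega\!\left(\frac{2^{c/\rho}\,\log^2 n}{\log(2+\rho)\,\log(2+\rho\log\log n)}\right).
\end{equation}
\end{theorem}

Both logarithms in the denominator are $O(\log(t_uw))$, so \eqref{eq:main} implies \eqref{eq:ko}. Table~\ref{tab} shows the gain. For $w=\Theta(\log n)$, minimizing over $\rho$ also gives
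\[
t_u\,t_q=\Omega\!\left(\frac{\log^3n}{\log\log\log n}\right),
\]
whereas \eqref{eq:ko} bounds this product only by $\Omega((\log n/\log\log n)^2)$.

\begin{table}[ht]
\centering
\begin{tabular}{@{}ll@{}}
\toprule
Insertion time & Query lower bound from Theorem~\ref{thm:informal}\\
\midrule
$O(1)$ & $n^{\Omega(1)}$\\
$O(\log^{1-\eps}n)$ & $2^{\Omega(\log^{\eps}n)}$\\
$o(\log n/\log\log n)$ & $(\log n)^{\omega(1)}$\\
$O(\log n)$ & $\Omega(\log^2n/\log\log\log n)$\\
$\log^{1+o(1)}n$ & $\omega\big((\log n/\log\log n)^2\big)$\\
\bottomrule
\end{tabular}
\caption{The trade-off for $w=\Theta(\log n)$ and unrestricted preprocessing. In every row the previous bound is $\Omega((\log n/\log\log n)^2)$.}\label{tab}
\end{table}

\paragraph{A tight polynomial bound in near-linear space.}
Let $M:=n+\sum_q|S_q|$. The obvious data structure stores each $S_q$ in a perfect hash table \cite{FKS84} and keeps $X$ as a list. It uses $O(M)$ cells, inserts in constant time, and answers a query after $k$ insertions in time $O(k)$. Polylogarithmically more space and almost logarithmically slower insertions do not help.

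\begin{theorem}[Near-linear space, informal]\label{thm:space-informal}
Fix $\eps>0$ and let $w=\Theta(\log n)$. If Phase~I uses $M\log^{O(1)}n$ cells and $t_u=o(\log n/\log\log n)$, then for every $k\le n^{1/2-\eps}$ the query time after $k$ insertions is $\Omega(k)$.
\end{theorem}

This allows error $1/3$, and holds even if all of $X$ is handed over at once. Theorem~\ref{thm:space} is the formal statement.

\paragraph{Corollaries: dynamic problems.}
The reductions collected in \cite[Appendix~A]{Ko26b} carry \eqref{eq:main} to every problem in Table~2 of that paper. These include subgraph connectivity, range mode, planar distances and distinct-color counting. For each of them, polylogarithmic query time requires worst-case update time $\Omega(\log N/\log\log N)$ on instances of size $N$, however the initial instance is preprocessed. See Appendix~\ref{sec:app}.

\paragraph{What remains open.}
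We do not improve the bound $\Omega((\log n/\log\log n)^2)$ on $\max(t_u,t_q)$, and we neither prove nor refute \Pat's conjecture that this maximum is polynomial. Barriers to such bounds are discussed in \cite{Ko26a,KLMS26}. The exponent $1/t_u$ meets an obstacle of its own. By Proposition~\ref{prop:bs}, a bound beyond $n^{O(1/t_u)}\log^{O(1)}n$ in our model would yield a superpolylogarithmic bound for the version in which $X$ arrives at once and is processed in linear time. We know of no such bound with unrestricted preprocessing.

\subsection{Proof overview}

\subsubsection{The outer layer: one random epoch}

We choose a random query time and a random scale $L$. The epoch is an interval of $L$ insertions that ends about $\beta L$ steps before the query. As in \cite{PD06} and in the work of \Pat{} and Tarni\c{t}\u{a} \cite{PT07}, we pay only for the cells that later insertions read from the epoch. Each read matters at few scales.

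For $\beta<1$ this resembles a Chronogram with ratio $1/\beta$. When insertions are fast, we can instead afford $\beta=2^{\Omega(1/\rho)}$. The epoch is then a tiny part of the recent past, and a fast query rarely probes it.

\subsubsection{The inner layer: sampling runs}

We use a variant of Ko's game. Alice knows the sets and everything outside the epoch. Bob sends her a small part of the epoch's work, and checks her simulation of the query. His message must be shorter than the epoch's $\Theta(L\log n)$ bits of entropy.

The epoch may write $Lt_uw$ bits. Sampling cells would thus lose a factor $\rho\log n$ for each probe of the query into the epoch. We instead cut the epoch into runs of consecutive insertions. Alice can replay a run from its elements and from the cells it reads from the rest of the epoch, and she recomputes all its writes for free. Few probes cross between runs, so the loss per probe falls to $O(1+\rho\log(t_uw))$.

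\subsubsection{The corruption bound}

View the sets as a random matrix $S$ of density $\theta$. An answer ``disjoint'' names entries of $S$ that contain ones noticeably less often than $\theta$. We bound this bias in two stages. Alice's replies are long in total, but she cannot aim them at the inserted elements. The record of the insertions is aimed at those elements, but it is short compared with the number of rows. Lemma~\ref{lem:corruption} has one term for each stage. It tolerates a loss of $\Omega(\log n)$ bits per inserted element, which is what our trade-off needs.

\subsubsection{Near-linear space}

Here we reveal a random sample of the Phase~I memory, enlarged by the cells that the insertions probe. The added cells are not identified, so each leaks only $O(\log\log n)$ bits about $X$. If $t_u=o(\log n/\log\log n)$, then $X$ keeps almost all of its entropy, and it is independent of $S$ given the sample. The query must then solve an ordinary two-party Disjointness problem, and must send $\Omega(\log n)$ bits per element of $X$.

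\paragraph{Organization.}
Section~\ref{sec:prelim} fixes the model. Sections~\ref{sec:main} and~\ref{sec:space} prove the two theorems, assuming the corruption bound, which is proved in Section~\ref{sec:corruption}. The reductions are in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cell-probe conventions}\label{sec:model}

An address and a cell each hold $w\ge\log n$ bits, and memory is zero before Phase~I. A probe returns the content of a cell and may then overwrite it. An operation sees its argument, its position in the sequence, and a random tape $R$ independent of the input. Everything else must be read from memory. We may assume that the final query does not write.

On every fixed input, the answer is wrong with probability at most $1/3$ and the query makes at most $t_q$ probes in expectation. \emph{Amortized insertion time} $t_u$ means that, for every input and every $j$, the first $j$ insertions make at most $jt_u$ probes in expectation. The number of insertions is not announced. The zero-error, worst-case model of \cite{Ko26b} is a special case.

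We take $t_u,t_q\ge1$. At the price of doubling $t_u$, every insertion makes at least one probe. Throughout, $n$ is sufficiently large, and $\log$ has base $2$.

\subsection{Information theory}

We write $H$, $I$ and $D$ for entropy, mutual information and KL divergence, in bits. We use the chain rule, data processing, and the following standard facts; see \cite{CT06}, and \cite{XR17} for (c).

\begin{fact}\label{fact:it}
\begin{enumerate}[label=(\alph*)]
\item If, given $B$, the variable $A$ has a prefix-free code of expected length $h$, then $H(A|B)\le h$. A list of $j$ cells, with addresses and contents, has such a code of length $(2w+1)j+1$.
\item For every fixed distribution $\nu$, we have $I(A;B|C)\le\E_{a,c}\,D(B|_{A=a,C=c}\,\|\,\nu)$.
\item (Donsker--Varadhan) If $g$ is bounded and $\E\exp g(A,B)\le1$ under the product of the marginals of $A$ and $B$, then $\E\,g(A,B)\le I(A;B)$ under their joint distribution.
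\end{enumerate}
\end{fact}

\begin{fact}\label{fact:markov}
Let $x$ be uniform on $N$ values and let $\pi(y):=\Pr[x=y\mid B]$. For $h>0$,
\[
\Pr[\pi(x)>2^h/N]\le(I(x;B)+1)/h.
\]
\end{fact}
\begin{proof}
The variable $\log(N\pi(x))$ has mean $I(x;B)$. Its negative part has mean at most $1$, since $z\log(1/z)\le1$ on $(0,1]$. Apply Markov's inequality to its positive part.
\end{proof}

We also need an elementary sum over scales.

\begin{fact}\label{fact:dyadic}
For $0<a\le b$, the sum of $\min(1,b/L)$ over the powers of two $L\ge a$ is at most $\log(b/a)+3$.
\end{fact}
\begin{proof}
At most $\log(b/a)+1$ terms have $L<b$. The others add up to at most $2$.
\end{proof}

\section{Main proof}\label{sec:main}

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c>0$ such that every data structure for Problem~\ref{prob} in the model of Section~\ref{sec:model} satisfies \eqref{eq:main}, with $\rho=t_uw/\log^2n$.
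\end{theorem}

If $t_uw>n^{1/1000}$, the right side of \eqref{eq:main} is $O(1)$. So in this section we assume
\begin{equation}\label{eq:small}
t_uw\le n^{1/1000}.
\end{equation}
Note also that $\rho\ge1/\log n$.

\subsection{The hard distribution}\label{sec:dist}

For $1\le T\le n$, fix disjoint blocks $B_1,\dots,B_T\subseteq[n]$ of size $N:=\lfloor n/T\rfloor$, and let $\theta:=1/(100T)$. The distribution $\cD_T$ makes the following independent choices.
\begin{itemize}
\item Each $y\in[n]$ joins each $S_q$ with probability $\theta$. We write $S\in\{0,1\}^{n\times n}$ for the incidence matrix.
\item For $j\in[T]$, insertion $j$ adds a uniform element $x_j\in B_j$.
\end{itemize}
One insertion per block, with a random query time, is also the setting of \cite{Ko26c}.

\begin{claim}\label{clm:dist}
Let query $q$ be asked after $\tau\le T$ insertions. Over $\cD_T$ and $R$:
\begin{enumerate}[label=(\alph*)]
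\item the answer is ``disjoint'' with probability at least $0.66$;
\item for each $j\le\tau$, the probability that $x_j\in S_q$ and the answer is ``disjoint'' is at most $\theta/3$.
\end{enumerate}
\end{claim}
\begin{proof}
We have $\Pr[x_j\in S_q]=\theta$, so the sets are disjoint with probability at least $0.99$. Apply the error guarantee to each fixed input.
\end{proof}

\paragraph{Setup.}
In this section, $T$ is the largest power of two that is at most $n^{1/20}$, so $N\ge n^{0.9}$. The query index $Q$ is uniform and independent of everything else. The \emph{scales} are the powers of two in $[T^{1/3},T^{2/3}]$. They form a set $\cL$ whose size $\ell$ satisfies $(\log n)/70\le\ell\le\log n$.

\subsection{Simulation theorem}

Fix a query time $\tau\le T$ and an interval $J\subseteq[\tau]$ of $L\ge10$ insertions, the \emph{epoch}. Put $Y:=(x_j)_{j\in[\tau]\setminus J}$. Let $F_q$ be the set of cells probed by query $q$ at time $\tau$. Let $U$ consist of $x_1,\dots,x_\tau$ followed by the contents returned to all probes of these insertions. From $(R,U)$ one can reconstruct every address probed and every value written. In particular $U$ is prefix-free given $R$, so
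\begin{equation}\label{eq:HU}
H(U|R)\le T(w+t_uw).
\end{equation}

We adapt the 2.5-round game of \cite{Ko26a,Ko26b}. Bob now prepares many messages, one of which should serve the query.

\begin{Protocol}
All players know $R$. The index set $\cA$ has at most $n^{1/10}$ elements.
\begin{itemize}[leftmargin=*]
\item \emph{Round 0.} Merlin gives $U$ to Bob.
\item \emph{Round 0.5.} For each $A\in\cA$, Bob computes a string $\Phi_A$ of $\lfloor L(\log n)/50\rfloor$ bits from $(R,U)$. He sends $(Y,\Phi_A)$ to a separate copy of Alice, who holds $S$.
\item \emph{Round 1.} For each $q$, copy $A$ returns a list $\Lambda_{q,A}$ of at most $n^{1/20}$ cells with their Phase~I contents. This list is a function of $(S,R,Y,\Phi_A)$.
\item \emph{Round 2.} A rule assigns to $(R,U,F_q)$ a value $a(q)\in\cA\cup\{\bot\}$. Whenever $a(q)\ne\bot$, every cell of $F_q$ must appear in $\Lambda_{q,a(q)}$.
\end{itemize}
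\caption{The game for $(\tau,J)$\label{prot}}
\end{Protocol}

The \emph{coverage} of a protocol is $\Pr[a(Q)\ne\bot]$. Each covered execution is assigned to exactly one message, so errors are not given extra weight. The equalizing coin of \cite{Ko26c,Ko26d} serves the same purpose.

Let $c_0:=10^{-7}$, let $K$ be a sufficiently large absolute constant, and put
\[
\varphi(\beta):=\min(1,\beta)\,(|\log\beta|+4),\qquad
\sigma:=\big\lceil K\big(1+\rho\log(t_uw)\big)\big\rceil,\qquad
r:=\left\lfloor\frac{\log n}{10\log(3\sigma)}\right\rfloor .
\]
By \eqref{eq:small}, $1\le r\le\log n$.

\begin{theorem}[Simulation theorem]\label{thm:sim}
Let $\beta\in[n^{-1/100},n^{1/100}]$ be an integer power of two with $\rho\,\varphi(\beta)\le c_0$. If
\begin{equation}\label{eq:fast}
t_q\le\frac{\beta\ell r}{50\,\varphi(\beta)},
\end{equation}
then for some $(\tau,J)$ there is a protocol with coverage at least $9/10$.
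\end{theorem}

\begin{proof}
Write $\varphi:=\varphi(\beta)$, and run all $T$ insertions. The \emph{source} of a probe of insertion $v$ is the last insertion $u<v$ that probed the same cell, if there is one. A query at time $\tau$ is treated as operation $\tau+1$, and the sources of its cells are defined in the same way.

\paragraph{Choosing the epoch.}
Let $G$ be the power of two in $[1600w,3200w)$. Independently of the input, $R$ and $Q$, choose $L\in\cL$ uniformly and set $\Delta:=L/G$. Then choose, independently and uniformly,
\[
\tau\in\{T/2+1,\dots,T\},\qquad g\in\{0,\dots,\beta L-1\},\qquad \xi\in\{0,\dots,\Delta-1\}.
\]
The epoch is $J:=\{\tau-g-L+1,\dots,\tau-g\}$. Our bounds on $\beta$, $w$ and $L$ ensure that $\beta L$ and $\Delta$ are positive integers and that $J\subseteq[\tau]$.

Number the probes of all insertions consecutively. A probe is \emph{marked} if its number is $\xi$ modulo $\Delta$, and an insertion is marked if it makes a marked probe. A \emph{run} is a maximal interval of unmarked insertions inside $J$. It has fewer than $\Delta$ probes, and hence fewer than $\Delta$ insertions. A probe made in $J$ is \emph{exposed} if it belongs to a marked insertion, or if it belongs to a run and its source lies in $J$ outside that run. Define:
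\begin{itemize}
\item $Z_1$, the number of probes of insertions $\tau-g+1,\dots,\tau$ with source in $J$;
\item $Z_2$, the number of cells of $F_Q$ with source in $J$;
\item $Z_3$, the number of probes made in $J$;
\item $Z_4$, the number of exposed probes if $Z_3\le100Lt_u$, and $0$ otherwise.
\end{itemize}

\begin{claim}[Averaging]\label{clm:avg}
\[
\E\frac{Z_1}{L}\le\frac{2t_u\varphi}{\ell},\qquad
\E Z_2\le\frac{t_q\varphi}{\beta\ell},\qquad
\E\frac{Z_3}{L}\le2t_u,\qquad
\E\frac{Z_4}{L}\le\frac{4t_u}{\ell}\big(\log(100t_uG)+3\big).
\]
\end{claim}
\begin{proof}
For $d\ge1$, Fact~\ref{fact:dyadic} with $a=d/(2\max(1,\beta))$ and $b=d/\min(1,\beta)$ gives
\begin{equation}\label{eq:scales}
\sum_{L\in\cL:\ d\le(1+\beta)L}\frac{\min(d,L,\beta L)}{L}\ \le\ \varphi .
\end{equation}
Fix the input and $R$. We bound the contribution of a single probe. The claim then follows, since in expectation the insertions make at most $Tt_u$ probes and the query at most $t_q$. Given $(L,g)$, the right endpoint of $J$ takes each value with probability at most $2/T$. In particular, a given insertion lies in $J$ with probability at most $2L/T$, which proves the bound on $Z_3$.

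\emph{The bound on $Z_1$.} Take a probe of insertion $v$ with source $u$, and let $d:=v-u$. It is counted only if the right endpoint of $J$ lies in $[u,v)\cap[u,u+L)\cap[v-g,v)$. This set has at most $\min(d,L,\beta L)$ integers, and is empty unless $d\le(1+\beta)L$. By \eqref{eq:scales}, the probe contributes at most $2\varphi/(T\ell)$ to $\E[Z_1/L]$.

\emph{The bound on $Z_2$.} Fix also $\tau$ and $Q$. Take a cell of $F_Q$ with source $u$, and let $d:=\tau+1-u$. It is counted exactly when $d-L\le g<d$. At most $\min(d,L,\beta L)$ of the $\beta L$ values of $g$ qualify, and none does unless $d\le(1+\beta)L$. By \eqref{eq:scales}, the cell contributes at most $\varphi/(\beta\ell)$.

\emph{The bound on $Z_4$.} Associate with a probe of insertion $v$ up to two \emph{stretches}: all probes of insertion $v$, and, if it has a source $u$, all probes of insertions $u,\dots,v$. If the probe is counted, then $v\in J$, and one of its stretches lies within $J$ and contains a marked probe. The size $s$ of that stretch is at most $100Lt_u$. Given $L$, a stretch of size $s$ contains a marked probe with probability $\min(1,sG/L)$, independently of $J$. So each stretch contributes to $\E[Z_4/L]$ at most
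\[
\frac{2}{T\ell}\sum_{L\in\cL:\ L\ge s/(100t_u)}\min(1,sG/L)\ \le\ \frac{2}{T\ell}\big(\log(100t_uG)+3\big),
\]
by Fact~\ref{fact:dyadic}.
\end{proof}

Call the insertions \emph{good} if each of $Z_1/L$, $Z_3/L$ and $Z_4/L$ is at most $50$ times its bound in Claim~\ref{clm:avg}. Call query $q$ \emph{good} if $|F_q|\le n^{1/20}$ and at most $r$ cells of $F_q$ have their source in $J$. By \eqref{eq:fast}, $\E Z_2\le r/50$ and $t_q\le n^{1/100}\log^2n\le n^{1/20}/50$. Five applications of Markov's inequality show that the insertions and query $Q$ are both good with probability at least $9/10$. Fix $(L,\tau,g,\xi)$ for which this remains true. The tape $R$ stays random.

\paragraph{Bob's messages.}
Bob can tell from $(R,U)$ whether the insertions are good. If they are not, his messages carry no entries and $a(q):=\bot$ for all $q$. Suppose they are good.

A message is a list of entries of two types. An \emph{element entry} gives some $x_j$, in at most $4\log n$ bits. A \emph{cell entry} $(j,\alpha,z)$ says that cell $\alpha$ holds $z$ just before operation $j$, in at most $4w$ bits. These lengths include a type tag. The \emph{base} consists of one cell entry for each probe counted by $Z_1$. The other entries are grouped into \emph{items}.
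\begin{itemize}
\item Each run forms an item, consisting of its elements and a cell entry for each of its exposed probes.
\item Each cell whose last probe up to time $\tau$ was made by a marked insertion of $J$ forms an item, consisting of its entry $(\tau+1,\alpha,z)$.
\end{itemize}
Thus each cell last probed in $J$ has an associated item: its own, or the run that last probed it.

Let $b:=L(\log n)/200$. The base takes at most $4wZ_1\le28000\,\rho\varphi L\log n\le b$ bits. Each item takes at most $8w\Delta$ bits. All items together take at most
\[
4L\log n+4wZ_4=O\big(1+\rho\log(t_uw)\big)\cdot b\ \le\ \sigma b
\]
bits, by the choice of $K$. Distribute the items among $\sigma r$ bins, always adding the next item to a lightest bin. Every bin then holds at most $b/r+8w\Delta$ bits.

Let $\cA$ be the family of $r$-element sets of bins. Then $|\cA|\le(3\sigma)^r\le n^{1/10}$. The message $\Phi_A$ consists of the base, the items in the bins of $A$, and a two-bit end marker. Since $8w\Delta r\le b$, its length is at most $3b+2$. We pad it to $\lfloor4b\rfloor$ bits, as Protocol~\ref{prot} requires.

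\paragraph{Alice's replay.}
Alice computes the Phase~I memory from $(S,R)$. For $j=1,\dots,\tau+1$ in order, she first copies all received entries $(j,\alpha,z)$ into her memory. If $j\le\tau$, she then executes insertion $j$ when she knows $x_j$, and skips it otherwise. At the end she runs query $q$. The list $\Lambda_{q,A}$ consists of the first $\lfloor n^{1/20}\rfloor$ distinct cells it probes, or all of them if there are fewer.

\begin{claim}[Replay]\label{clm:replay}
Every insertion that Alice executes behaves as in the true execution. So does query $q$, provided $\Phi_A$ contains the item of every cell of $F_q$ with source in $J$.
\end{claim}
\begin{proof}
Use induction on the operation $v$, and consider a cell that $v$ probes in the true execution. All entries state true contents, and all earlier executed insertions were faithful. So Alice's copy of the cell is correct just before $v$ if the probe has no source, if its source was executed, or if she received an entry for the cell at time $v$.

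One of these cases always applies. All insertions outside $J$ are executed, so assume that the source lies in $J$. If $v$ is in a received run, the source is in the same run, or the probe is exposed and has an entry. If $v$ is an insertion after $J$, the base has an entry. If $v$ is the query, the cell's item is either its entry or the run containing its source.
\end{proof}

A good query needs at most $r$ items. Let $a(q)$ be the first $A\in\cA$ whose bins contain them all, and let $a(q):=\bot$ if $q$ is not good. This is a function of $(R,U,F_q)$. By Claim~\ref{clm:replay} it meets the requirement of Round~2, and the coverage is at least $9/10$.
\end{proof}

\subsection{Communication lower bound}

The next lemma limits how well a weight vector $W$ can avoid the ones of $S$. Its proof is in Section~\ref{sec:corruption}.

\begin{lemma}[Corruption with side information]\label{lem:corruption}
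Let $S=(S_e)$ be a finite sequence of independent bits, each with mean $\theta\in(0,1)$. Let $C$ be a random variable and let $W=(W_e)$ be a random vector with entries in $[0,1]$, both arbitrarily correlated with $S$. Put
\[
\theta_e:=\Pr[S_e=1\mid C,S_{<e}],\qquad d_e:=D\big(\mathrm{Ber}(\theta_e)\,\|\,\mathrm{Ber}(\theta)\big).
\]
Then
\[
\theta\,\E\|W\|_1-\E\ip{W,S}\ \le\ \sqrt{2\theta\,\E\|W\|_1\cdot\E\ip{W,d}}\ +\ \sqrt{2\theta\,\E\|W\|_2^2\cdot I(S;W|C)} .
\]
\end{lemma}

We apply it to the matrix $S$, with the entries $e=(q,y)$ in any fixed order. The vector $d$ is nonnegative and is a function of $(S,C)$. Since the entries of $S$ are independent,
\begin{equation}\label{eq:d}
\E\,d_e=I(S_e;C|S_{<e}),\qquad\text{and so}\qquad\sum_e\E\,d_e=I(S;C).
\end{equation}

\begin{lemma}[Communication lower bound]\label{lem:comm}
For every $(\tau,J)$, every protocol has coverage less than $9/10$.
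\end{lemma}

\begin{proof}
Suppose not. Let $V_A:=(S,R,Y,\Phi_A)$ be the view of copy $A$. For $j\in J$, call $y\in B_j$ \emph{$A$-light} if $\Pr[x_j=y\mid V_A]\le n^{-1/2}$, and $A$-heavy otherwise.

\emph{Most inserted elements are light.} Fix $(S,R,Y)$. The elements $x_j$, $j\in J$, are still independent and uniform. Each $A$ and each possible value of $\Phi_A$ determine at most $\sqrt n$ heavy elements per block, which is at most an $n^{-0.4}$ fraction of the block. Take a union bound over $A$, the value of $\Phi_A$, and a subset of $J$. The probability that, for some $A$, at least $L/10$ of the $x_j$ are $A$-heavy is at most
\[
n^{1/10}\cdot n^{L/50}\cdot2^L\cdot n^{-0.04L}=n^{1/10}\big(2n^{-0.02}\big)^L=o(1).
\]

\emph{The answers find biased entries.} Set $W^A_{q,y}:=1$ if $a(q)=A$, query $q$ answers ``disjoint'', and $y$ is an $A$-light element inserted during $J$. Set $W^A_{q,y}:=0$ otherwise. By the previous step and Claim~\ref{clm:dist}(a),
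\[
\sum_A\E\|W^A\|_1\ \ge\ n\cdot0.9L\cdot(0.66-0.1-o(1))\ \ge\ nL/2.
\]
Each query is assigned to at most one $A$, so Claim~\ref{clm:dist}(b) gives $\sum_A\E\ip{W^A,S}\le\theta nL/3$. Hence
\begin{equation}\label{eq:gap}
\sum_{A\in\cA}\Big(\theta\,\E\|W^A\|_1-\E\ip{W^A,S}\Big)\ \ge\ \theta nL/6 .
\end{equation}

\emph{One message yields little bias.} Fix $A$ and write $W:=W^A$. Following \cite{KW20,Ko26a}, we condition on the replies to all queries at once: let $C:=(R,\Lambda_{1,A},\dots,\Lambda_{n,A})$. Since $R$ is independent of $S$, Fact~\ref{fact:it}(a) gives $I(S;C)\le3wn^{21/20}$. The vector $d$ is a function of $V_A$, and lightness gives $\E[W_e\mid V_A]\le n^{-1/2}$. By \eqref{eq:d} and \eqref{eq:small},
\[
\E\ip{W,d}\le n^{-1/2}\,I(S;C)\le n^{0.6}.
\]

Next, $W$ is determined by $C$, $U$, and the $L$ bits saying which inserted elements are light. Indeed, $(C,U)$ gives the content at time $\tau$ of every cell in $\Lambda_{q,A}$. Run query $q$ on these contents. If it leaves the list, then $a(q)\ne A$. Otherwise we learn its answer and $F_q$, and hence $a(q)$. So by \eqref{eq:HU},
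\[
I(S;W|C)\le H(U|R)+L\le n^{0.6}.
\]

Finally, $\|W\|_1=\|W\|_2^2\le nL$ and $\theta nL\ge n^{0.9}$. Lemma~\ref{lem:corruption} bounds each term of \eqref{eq:gap} by
\[
2\sqrt{2\theta nL\cdot n^{0.6}}\ \le\ 3n^{-0.15}\,\theta nL .
\]
There are at most $n^{0.1}$ terms, which contradicts \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $t_uw=\rho\log^2n$, we have $\sigma=O((2+\rho\log\log n)^2)$. Theorem~\ref{thm:sim} and Lemma~\ref{lem:comm} therefore give
\[
t_q=\Omega\!\left(\frac{\beta}{\varphi(\beta)}\cdot\frac{\log^2n}{\log(2+\rho\log\log n)}\right)
\]
for every power of two $\beta\in[n^{-1/100},n^{1/100}]$ with $\rho\varphi(\beta)\le c_0$. Let $c:=c_0/4$. It remains to choose such a $\beta$ with $\beta/\varphi(\beta)=\Omega(2^{c/\rho}/\log(2+\rho))$.

If $\rho\le c_0/8$, take $\beta:=2^i$ with $i:=\lfloor c_0/(2\rho)\rfloor\ge4$. Then $\varphi(\beta)=i+4\le c_0/\rho$, and $\beta\le n^{c_0}$ because $\rho\ge1/\log n$. Moreover $\beta/\varphi(\beta)=\Omega(2^{i/2})=\Omega(2^{c/\rho})$.

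If $\rho>c_0/8$, take $\beta:=2^{-i}$ with $i:=\lceil2\log(8\rho/c_0)\rceil$. Then $\varphi(\beta)\le4\cdot2^{-i/2}\le c_0/\rho$, and $1/\beta=O(\rho^2)\le n^{1/100}$ by \eqref{eq:small}. Here $\beta/\varphi(\beta)=1/(i+4)=\Omega(1/\log(2+\rho))$ and $2^{c/\rho}\le4$.
\end{proof}

\section{A tight bound in near-linear space}\label{sec:space}

A data structure has \emph{space overhead} $\lambda\ge1$ if Phase~I leaves at most $\lambda(n+\sum_q|S_q|)$ nonzero cells. Its preprocessing time is still unrestricted.

\begin{theorem}\label{thm:space}
Fix $\eps\in(0,1/2)$ and let $\gamma:=\eps/100$. Let $1\le k\le n^{1/2-\eps}$. Consider a data structure for Problem~\ref{prob} with error $1/3$ and space overhead $\lambda$, which processes any $k$ insertions with at most $kt_u$ probes in expectation, where
\[
1\le t_u\le\frac{\gamma\log n}{\log(\lambda w)} .
\]
Then on some input with $k$ insertions, the query makes at least $\gamma k(\log n)/w$ probes in expectation. This holds even if the $k$ elements are given together.
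\end{theorem}

\begin{proof}
Suppose that the query is faster on every such input. Use the distribution $\cD_k$, so that $N\ge n/(2k)$ and $\theta nk=n/100$. Identify $X$ with $(x_1,\dots,x_k)$. The hypothesis implies $t_uw\le n^\gamma\log n$.

\paragraph{The planted sample.}
Let $\mu$ be the Phase~I memory, a function of $(S,R)$. Let $P$ be the set of cells probed in Phase~II. Let $\Gamma_0$ contain each of the $2^w$ addresses independently with probability $p:=1/(10^4\lambda w)$, and put $\Gamma:=\Gamma_0\cup P$. Hiding a set in a random sample in this way is familiar from proofs of the spread lemma \cite{ALWZ21,MNSZ22}. Define
\[
C_0:=(R,\Gamma_0,\mu|_{\Gamma_0}),\qquad C:=(R,\Gamma,\mu|_\Gamma),\qquad \Pi_q:=(F_q,\mu|_{F_q},z_q),
\]
where $F_q$ is the set of cells probed by query $q$ and $z_q$ is its answer. By Fact~\ref{fact:it}(a),
\begin{equation}\label{eq:Pi}
H(\Pi_q)\le4\gamma k\log n .
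\end{equation}

\begin{claim}[Independence]\label{clm:ind}
$S$ and $X$ are independent given $C$, and also given $(C,\Pi_q)$ for each $q$.
\end{claim}
\begin{proof}
Fix the tape and a value of $(C,\Pi_q)$. A pair $(S,X)$ can produce this value exactly when two conditions hold. The first is that $\mu$ has the stated contents on $\Gamma\cup F_q$, which depends only on $S$. The second is that, run on the stated contents, Phase~II stays inside $\Gamma$, and the query probes exactly $F_q$ and answers $z_q$. This depends only on $X$, and so does the resulting set $P$.

When both hold, the sample equals $\Gamma$ with probability $p^{|\Gamma|-|P|}(1-p)^{2^w-|\Gamma|}$, again a function of $X$ alone. So the likelihood factors, and the prior is a product. The argument for $C$ alone omits the query.
\end{proof}

Let $\pi_q(y):=\Pr[y\in X\mid C,\Pi_q]$ and $\kappa:=n^\eps/N$.

\begin{claim}[The update side]\label{clm:light}
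For every $q$, we have $\sum_{j\le k}\Pr[\pi_q(x_j)>\kappa]\le k/10$.
\end{claim}
\begin{proof}
Given $(S,R,X)$, the distribution of $\Gamma$ has divergence $|P|\log(1/p)$ from that of $\Gamma_0$. The view $C$ is a function of $(S,R,\Gamma)$, and $X$ is independent of $(S,R)$. By Fact~\ref{fact:it}(b),
\[
I(X;C)\le I(X;\Gamma\mid S,R)\le kt_u\log(1/p)\le2\gamma k\log n .
\]
The $x_j$ are independent, so with \eqref{eq:Pi} we get $\sum_jI(x_j;C,\Pi_q)\le6\gamma k\log n$. Fact~\ref{fact:markov} bounds the sum in the claim by $(6\gamma k\log n+k)/(\eps\log n)\le k/10$.
\end{proof}

Define $d$ from $C$ as in Lemma~\ref{lem:corruption}. The sample may confine $X$ to few columns, and may be long enough to describe those columns completely. The next claim shows that its information is not concentrated there.

\begin{claim}[The query side]\label{clm:columns}
$\E\sum_{q}\sum_{y\in X}d_{q,y}\le\theta nk/800$.
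\end{claim}
\begin{proof}
By Claim~\ref{clm:ind}, conditioning further on $X=x$ does not change $\theta_e$. Given $X=x$, the entries of $S$ are still independent with mean $\theta$. Hence $\E[d_e\mid X=x]=I(S_e;C\mid S_{<e},X=x)$. Now $C$ is a function of $C_0$ and $\Pi:=(P,\mu|_P)$, and $(S,C_0)$ is independent of $X$. So
\[
\E[d_e\mid X=x]\ \le\ I(S_e;C_0\mid S_{<e})+I(S_e;\Pi\mid C_0,S_{<e},X=x).
\]
Sum over the entries $e$ in the columns of $x$, and average over $x$. In the first term, each entry is counted with probability at most $1/N$. In the second, extend the sum to all entries. By the chain rule the total is at most $I(S;C_0)/N+H(\Pi)$.

The expected number of nonzero cells in $\Gamma_0$ is at most $p\lambda(n+\theta n^2)\le2p\lambda\theta n^2$. Listing them determines $C_0$ given $(R,\Gamma_0)$, and this pair is independent of $S$. So Fact~\ref{fact:it}(a) gives $I(S;C_0)\le6p\lambda w\theta n^2+1$. It also gives $H(\Pi)\le4kt_uw=o(n)$. The total is therefore at most $0.0012\,\theta nk+o(n)\le\theta nk/800$.
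\end{proof}

\paragraph{The contradiction.}
Set $W_{q,y}:=\pi_q(y)$ if $z_q$ is ``disjoint'' and $\pi_q(y)\le\kappa$. Set $W_{q,y}:=0$ otherwise. Then $\|W\|_1\le nk$ and $\|W\|_2^2\le\kappa nk$. By Claims~\ref{clm:dist}(a) and~\ref{clm:light},
\[
\E\|W\|_1=\sum_{q,j}\Pr[z_q\text{ is ``disjoint'' and }\pi_q(x_j)\le\kappa]\ \ge\ 0.56\,nk .
\]
By Claim~\ref{clm:ind}, $\pi_q(y)=\Pr[y\in X\mid S,C,\Pi_q]$. So inside an expectation we may replace $\pi_q(y)$ by the indicator of $y\in X$ whenever it multiplies a function of $(S,C,\Pi_q)$. Claims~\ref{clm:dist}(b) and~\ref{clm:columns} then give
\[
\E\ip{W,S}\le\theta nk/3,\qquad\E\ip{W,d}\le\theta nk/800 .
\]
Since $W$ is a function of $(C,\Pi_1,\dots,\Pi_n)$, \eqref{eq:Pi} gives $I(S;W|C)\le4\gamma nk\log n$. Apply Lemma~\ref{lem:corruption} and divide by $\theta nk$:
\[
0.56-\frac13\ \le\ \frac1{20}+\sqrt{800\,\gamma\,\kappa k\log n}.
\]
But $\kappa k\le2n^{\eps}k^2/n\le2n^{-\eps}$, so the square root tends to $0$. This is a contradiction.
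\end{proof}

\section{A corruption bound with side information}\label{sec:corruption}

The second half of the proof below is a one-sided martingale form of the bounds of Russo and Zou \cite{RZ16} and Xu and Raginsky \cite{XR17} on the bias of an adaptively chosen statistic.

\begin{proof}[Proof of Lemma~\ref{lem:corruption}]
Let $\eta_e:=\min(\theta_e,\theta)$. The left side of the lemma equals
\[
\E\sum_eW_e(\theta-\eta_e)\ +\ \E\ip{W,\eta-S}.
\]

\emph{The first term.} In natural units, $z\mapsto D(\mathrm{Ber}(z)\|\mathrm{Ber}(\theta))$ and its derivative vanish at $\theta$. Its second derivative is $1/(z(1-z))$, which is at least $1/\theta$ on $(0,\theta]$. Hence $(\theta-\eta_e)^2\le2\theta d_e$, and measuring $d_e$ in bits only increases it. By Cauchy--Schwarz,
\[
\E\sum_eW_e(\theta-\eta_e)\le\sqrt{\E\|W\|_1\cdot2\theta\,\E\ip{W,d}} .
\]

\emph{The second term.} Fix $s>0$ and a value of $C$. Then $\eta_e$ is a function of $S_{<e}$. For every constant $z\ge0$,
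\[
\E[\exp(-zS_e)\mid S_{<e}]\ \le\ \exp\big(-\eta_e(1-\exp(-z))\big)\ \le\ \exp\big(-z\eta_e+\theta z^2/2\big).
\]
The first step uses $\theta_e\ge\eta_e$. The second uses $1-\exp(-z)\ge z-z^2/2$ and $\eta_e\le\theta$. Define
\[
g(S,W):=s\ip{W,\eta-S}-s^2\theta\|W\|_2^2/2 .
\]
For a fixed vector $W$, apply the inequality above with $z=sW_e$, from the last entry to the first. This gives $\E_S\exp g(S,W)\le1$. So Fact~\ref{fact:it}(c) applies for each value of $C$, and averaging over $C$ yields
\[
\E\ip{W,\eta-S}\ \le\ \frac{I(S;W|C)}{s}+\frac{s\theta}{2}\,\E\|W\|_2^2 .
\]
The infimum over $s>0$ is $\sqrt{2\theta\,\E\|W\|_2^2\cdot I(S;W|C)}$.
\end{proof}

\appendix
\section{Reductions}\label{sec:app}

In this appendix, $N$ is the size of the target instance and words have logarithmic size.

\begin{corollary}
Take any problem in \cite[Table~2]{Ko26b}, and a zero-error data structure for it with worst-case update time $t_u$ and expected query time $t_q$. The quantity listed in that table, $t_q$ or $t_u+t_q$, satisfies \eqref{eq:main} with $N$ in place of $n$ and a suitable constant $c>0$. In particular, $t_u=O(1)$ implies $t_q=N^{\Omega(1)}$, and $t_q=\log^{O(1)}N$ implies $t_u=\Omega(\log N/\log\log N)$.
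\end{corollary}
\begin{proof}
The proof of \cite[Lemma~A.1]{Ko26b}, with the reductions following it, turns the target data structure into one for Problem~\ref{prob} with $n=N^{\Theta(1)}$. Its word size is $O(w)$, its insertion time is $O(t_u)$, and its query time is within a constant factor of the listed quantity. So $\rho$ changes by a constant factor, and Theorem~\ref{thm:main} applies.
\end{proof}

When the sets themselves are loaded by insertions, the space hypothesis of Theorem~\ref{thm:space} is automatic.

\begin{corollary}
Consider incremental reachability to a fixed sink in depth-$2$ DAGs on $N$ vertices, starting from no edges and zero memory, with error $1/3$. Worst-case insertion time $o(\log N/\log\log N)$ implies expected query time at least $N^{1/2-o(1)}$.
\end{corollary}
\begin{proof}
Use the graph of \cite{Pat10}, with vertices $u_q$, $v_y$ and a sink. Phase~I inserts $(u_q,v_y)$ for $y\in S_q$, and inserting $y$ into $X$ joins $v_y$ to the sink. Then $u_q$ reaches the sink exactly when $S_q\cap X\ne\emptyset$. Phase~I writes at most $t_u\sum_q|S_q|$ cells, and one further cell can hold the number of edges inserted. So Theorem~\ref{thm:space} applies with $\lambda=O(t_u)$, for every fixed $\eps$.
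\end{proof}

Finally, the transformation of Bentley and Saxe \cite{BS80} explains the exponent $1/t_u$.

\begin{proposition}\label{prop:bs}
Suppose that for every $k\le n$, some zero-error data structure processes a set $X$ of size $k$, given at once, with $O(k)$ probes, and then has query time $t$. Then for every integer $1\le h\le\log n$, Problem~\ref{prob} has a zero-error data structure with amortized insertion time $O(h)$ and query time $O(h\,n^{1/h}\,t)$.
\end{proposition}
\begin{proof}
Let $B:=\lceil n^{1/h}\rceil$, and discard repeated insertions using an array of flags. Partition $X$ into batches, with fewer than $B$ of each size $B^i$, $0\le i\le h$. When $B$ batches of one size accumulate, merge them. Keep one read-only Phase~I memory for each size. For each batch, store its elements and a perfect hash table of the cells written when processing it. Creating a batch takes time linear in its size, and each element takes part in at most $h+1$ creations. A query is put to each of the at most $(h+1)B$ batches.
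\end{proof}

\end{document}
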